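\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}\newcommand{\HH}{\mathbb H}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\cF}{\mathcal F}\newcommand{\fF}{\mathfrak F}
\newcommand{\eps}{\varepsilon}\newcommand{\hgt}{\operatorname{ht}}\newcommand{\tr}{\operatorname{tr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Random waves and Planck-scale mass equidistribution for additive lifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be the weight $k$ additive lift of a cuspidal Hecke eigenform to the even unimodular lattice of signature $(2,n)$, $n\ge10$. These forms are the higher-dimensional Saito--Kurokawa lifts. We prove unconditionally that every limit of $F$ at the Planck scale $k^{-1/2}$ has the moments of the Gaussian entire function in all orders below $n/2-1$. In particular, the random wave conjecture holds in the limit of large dimension. For each fixed $n$ we deduce that the mass and the zeros of $F$ equidistribute in almost every ball, down to the Planck scale. We also determine the growth of $\|F\|_p$ for $2\le p\le n/2-1$.
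\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background}
Holomorphic quantum unique ergodicity asserts that the mass of a Hecke eigenform of large weight is evenly distributed. Holowinsky and Soundararajan \cite{HS} proved it on the modular surface, where it implies that the zeros equidistribute \cite{Ru}. Cogdell and Luo \cite{CL} conjectured it for Siegel modular forms, and J\"a\"asaari, Lester and Saha \cite{JLS} established it for Saito--Kurokawa lifts under the Generalized Riemann Hypothesis (GRH).

Mass equidistribution is the coarsest prediction of Berry's random wave model \cite{Be}. The model says that, at the scale of its wavelength, an eigenfunction looks like a Gaussian field. We study this prediction on orthogonal modular varieties, of which the Siegel threefold is the case of signature $(2,3)$.

Let $V=V_+\oplus V_-=\R^2\oplus\R^n$, with $(v,v)=|v_+|^2-|v_-|^2$. Let $L\subset V$ be an even lattice, $\Gamma$ its stabilizer in $G=\SO(V)^\circ$, and $X=\Gamma\backslash G$, with its invariant probability measure. Put $Z_0=(1,i)\in V_+\otimes\C$, and let $\mathcal C$ be the component of $\{Z\in V\otimes\C:(Z,Z)=0,\ (Z,\bar Z)>0\}$ containing $Z_0$. A modular form of weight $k$ is a $\Gamma$-invariant holomorphic function $F$ on $\mathcal C$, homogeneous of degree $-k$. We view it as the function $F(h)=F(hZ_0)$ on $X$, normalized by $\|F\|_2=1$. The symmetric space $\mathcal D=\mathcal C/\C^\times$ has the chart
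\[
Z(\zeta)=Z_0+2\zeta+(\zeta\cdot\zeta)\bar Z_0,\qquad \zeta\in V_-\otimes\C=\C^n .
\]
Choosing $h\in X$ at random and magnifying to the Planck scale gives the random holomorphic function
\[
\cF_h(z)=F\big(hZ(z/\sqrt{2k})\big),\qquad |z|<\sqrt k .
\]
A \emph{local limit} is a limit in law of $\cF_h$, for locally uniform convergence, along a sequence with $k\to\infty$. The \emph{Gaussian entire function} on $\C^n$ is $\sum_\alpha g_\alpha z^\alpha/\sqrt{\alpha!}$, where the $g_\alpha$ are independent standard complex Gaussians. In the formulation by local limits of \cite{ABL,In}, Berry's prediction reads as follows.

\begin{conj}\label{conj}
The only local limit of cuspidal Hecke eigenforms is the Gaussian entire function.
\end{conj}

\subsection{Results}
From now on $L$ is unimodular and $n\ge10$. Thus $n\equiv2\pmod 8$, and
\[
J=n/2-1
\]
is a multiple of $4$. The additive lift of Oda \cite{Od} and Rallis--Schiffmann \cite{RSc}, also called the Gritsenko lift, sends cusp forms of weight $\kappa=k-J$ for $\SL_2(\Z)$ to cusp forms of weight $k$ for $\Gamma$. Its counterpart in signature $(2,3)$ is the Saito--Kurokawa lift. In all our results, $F$ runs through any sequence of lifts of Hecke eigenforms with $k\to\infty$. No unproved hypothesis is used.

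\begin{thm}\label{main}
Every such sequence has a local limit, and every local limit $\sum_\alpha\xi_\alpha z^\alpha/\sqrt{\alpha!}$ satisfies
\[
\E\,P(\xi,\bar\xi)=\E\,P(g,\bar g)
\]
for all polynomials $P$ of degree less than $J$. If $P$ is nonnegative and of degree $J$, then $\E\,P(\xi,\bar\xi)\le\E\,P(g,\bar g)$.
\end{thm}

Consequently Conjecture \ref{conj} holds for the lifts up to an error that tends to zero with the dimension.

\begin{cor}\label{berry}
{\rm(a)} With an absolute constant $C$,
\[
\limsup_{k\to\infty}\ \sup_{t\in\R}\Big|\mathbb P\big(\sqrt2\operatorname{Re}F\le t\big)-\frac1{\sqrt{2\pi}}\int_{-\infty}^te^{-x^2/2}dx\Big|\le\frac C{\sqrt n}.
\]
{\rm(b)} There is a function $k(n)$ with the following property. For each $n$, take the lift of any eigenform with $k\ge k(n)$. Then for every fixed $m$ the restriction of $\cF_h$ to $\C^m$ converges in law, as $n\to\infty$, to the Gaussian entire function on $\C^m$.
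\end{cor}

For fixed $n$ we obtain mass equidistribution at the optimal scale. Let $\mathcal M(h,r)$ be the mean of $|F|^2$ over the geodesic ball in $\mathcal D$ of radius $r$ about $hZ_0$.

\begin{thm}\label{mass}
If $r_k\le1$ and $r_k\sqrt k\to\infty$, then
\[
\int_X|\mathcal M(h,r_k)-1|\,dh\longrightarrow0 .
\]
In particular $\int_X\phi|F|^2\to\int_X\phi$ for every bounded continuous $\phi$ on $\Gamma\backslash\mathcal D$. If $n\ge18$ and $r_k\sqrt k$ is bounded, then $\mathcal M(h,r_k)$ does not tend to $1$ in probability.
\end{thm}

The zeros equidistribute at the same scale.

\begin{thm}\label{zeros}
Let $R_k\to\infty$ with $R_k=o(\sqrt k)$, and let $\mathcal Z_h$ be the zero divisor of $z\mapsto\cF_h(R_kz)$. For each smooth compactly supported $(n-1,n-1)$-form $\Xi$ on $\C^n$,
\[
\frac1{R_k^2}\int_{\mathcal Z_h}\Xi\longrightarrow\frac i{2\pi}\int_{\C^n}\partial\bar\partial|z|^2\wedge\Xi\qquad\text{in probability.}
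\]
\end{thm}

In Theorem \ref{main} it is essential to pass to the limit before taking moments. The fourth moment of $F$ itself is already unbounded.

\begin{thm}\label{Lp}
For $2\le p\le J$ we have
\[
\|F\|_p=k^{\delta(p)+o(1)},\qquad \delta(p)=\max\Big(0,\ \frac{n-2}4-\frac n{2p}\Big).
\]
\end{thm}

\begin{rem}
We do not prove Conjecture \ref{conj} for any fixed $n$. Our method also does not reach signature $(2,3)$, or eigenforms that are not lifts.
\end{rem}

\subsection{Overview of the proof}
The Taylor coefficients of $\cF_h$ are lattice sums $\sum_{v\in L}\phi(h^{-1}v)$, with $\phi$ built from the elliptic eigenform $f$. By the Siegel--Weil formula, the mean of a product of $j\le J$ such sums is a series over the Lagrangian sublattices $\Lambda$ of $\Z^2\oplus\dots\oplus\Z^2$. The Lagrangians that split into pairs give exactly Wick's formula for Gaussian moments. We must show that all the others are negligible.

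The part of $f$ high in the cusp makes this false, and is responsible for Theorem \ref{Lp}. It has small $L^2$-norm, so removing it hardly changes the local limits. After its removal, $\phi$ is uniformly smooth along $V_-$, and these $n$ variables make the series converge. The saving comes from the two variables in $V_+$, where $\phi$ oscillates. We intersect $\Lambda$ with the first $t$ summands, for $t=1,\dots,j$. Each step costs an $L^2$-norm or a sup-norm. Unless a pair splits off, the first nontrivial step gains a power of $k$, uniformly in $\Lambda$. One source of this gain is that a function of large angular momentum has small Gowers $U^3$-norm.

\subsection{Comparison with other work}
On modular curves, the Gaussian fourth moment is known for Eisenstein series after regularization \cite{DK} and for dihedral Maass forms \cite{HK}. For Hecke--Maass forms see \cite{BK}, which assumes the Lindel\"of hypothesis, and the recent preprint \cite{Pre}. For holomorphic forms, Gaussian moments are conjectured in \cite{BKY,Hua}, and the fourth moment is bounded under GRH \cite{Ze}. Equidistribution in almost every ball whose radius exceeds the Planck scale by a power is proved in \cite{Hum} for Maass forms under the Lindel\"of hypothesis, and in \cite{HK} for dihedral forms. The results for lifts in \cite{JLS,dFS} concern fixed test functions. The argument of \cite{JLS} bounds shifted convolution sums by moments of central $L$-values, and ours is unrelated to it.

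The case $j=2$ of our computation is the Rallis inner product formula. The use of higher moments parallels the use of Rogers's formula for random lattices of large dimension \cite{SS}. Over finite fields, sums over Lagrangians describe the moments of random stabilizer states \cite{GNW}, and the idea of controlling such terms by a $U^3$-norm comes from that subject; see \cite{Bi}. The lower bound in Theorem \ref{Lp} follows the principle of \cite{RSa} that theta lifts are large on special cycles. The passage from mass to zeros is that of \cite{SZ,Ru}.

\subsection{Plan for the paper}
Section \ref{s:lift} sets up the lift and the Siegel--Weil formula. Section \ref{s:red} reduces Theorem \ref{main} and Corollary \ref{berry} to two propositions, proved in Sections \ref{s:key} and \ref{s:flat}. Section \ref{s:Lp} treats $L^p$-norms, and Section \ref{s:zeros} treats mass and zeros.

\subsection{Notation}
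\subsubsection{General}
We write $e(x)=e^{2\pi ix}$ and $Q(v)=(v,v)/2$, and we assume that $k$ is large. Implied constants may depend on $n$, on $\eps>0$ and on fixed multi-indices $\alpha$. On the upper half-plane $\HH$ we write $\tau=x+iy$ and $d\mu=y^{-2}dx\,dy$. The hyperbolic distance is $d$, and $\fF$ is the standard fundamental domain. For a cusp form $f$ of weight $\kappa$ we put $f^*=y^{\kappa/2}\bar f$.

\subsubsection{The Weil representation}
Let $\omega=\omega^+\otimes\omega^-$ be the Weil representation of $\Sp_{2j}(\R)$ on the Schwartz space $\mathcal S(V^j)$, where $\omega^\pm$ acts on $\mathcal S(V_\pm^j)$. Its restriction to $\SL_2(\R)^j$ is the tensor product of the representations with $j=1$. The standard upper triangular matrix $g_\tau$ sending $i$ to $\tau$ acts by
\[
\omega^\pm(g_\tau)\varphi(v)=y^{\dim V_\pm/4}e(xQ(v))\varphi(\sqrt y\,v).
\]
Complex conjugation twists $\omega^\pm$ by the automorphism $\operatorname{diag}(1,-1)$ of $\SL_2$. The orthonormal Hermite functions on $V_-$ are defined by
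\begin{equation}\label{herm}
\sum_\alpha H_\alpha(x)\frac{t^\alpha}{\sqrt{\alpha!}}=2^{n/4}\exp\big(-\pi|x|^2+2\sqrt\pi\,x\cdot t-\tfrac12t\cdot t\big).
\end{equation}
On $V_+$ we use the coordinate $s=v_1-iv_2$ and the unit vectors
\[
\psi_\ell=c_\ell s^\ell e^{-\pi|s|^2},\qquad c_\ell^2=2(2\pi)^\ell/\ell!.
\]
Under $\SO(2)\subset\SL_2(\R)$, the vectors $H_\alpha$ and $\psi_\ell$ have weights $-|\alpha|-n/2$ and $\ell+1$. Direct integration gives
\begin{equation}\label{coef}
|\langle\omega^+(g_\tau)\psi_\ell,\omega^+(g_{\tau'})\psi_\ell\rangle|=\big(\cosh\tfrac12d(\tau,\tau')\big)^{-\ell-1},\qquad
\int_\HH\big(\cosh\tfrac12d(\tau,i)\big)^{-a}d\mu=\frac{8\pi}{a-2}.
\end{equation}

\section{Additive lifts and the Siegel--Weil formula}\label{s:lift}

\subsection{Lagrangians}
Let $W=\Z^2$ with its symplectic form, and write $W^j=W_1\oplus\dots\oplus W_j$. A \emph{Lagrangian} is a primitive isotropic sublattice $\Lambda\subset W^j$ of rank $j$. It is spanned by the bottom rows $(C\ D)$ of some $\gamma\in\Sp_{2j}(\Z)$. Fix such a $\gamma$, and for $Y\ge1$ put
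\[
\delta_\Lambda(\Phi)=\omega(\gamma)\Phi(0),\qquad\delta^\pm_\Lambda(\Phi)=\omega^\pm(\gamma)\Phi(0),\qquad\hgt_Y(\Lambda)=Y^{-j/2}|\det(iYC+D)|.
\]
Since $n\equiv2\pmod8$, the functional $\delta_\Lambda=\delta_\Lambda^+\otimes\delta_\Lambda^-$ does not depend on the choice of $\gamma$. The Siegel Eisenstein series $\sum_\Lambda\hgt_1(\Lambda)^{-\sigma}$ converges for $\sigma>j+1$.

For $\Phi\in\mathcal S(V^j)$ let $\Theta\Phi(h)=\sum_{x\in L^j}\Phi(h^{-1}x)$. This is unchanged if $\Phi$ is replaced by $\omega(\gamma)\Phi$ with $\gamma\in\Sp_{2j}(\Z)$. The Siegel--Weil formula \cite[Th\'eor\`eme 5]{We} holds with absolute convergence when $\dim V>2j+2$. Now $L$ is alone in its genus, and $\mathrm O(L)$ meets every component of $\mathrm O(V)$. So the formula reads
\begin{equation}\label{SW}
\E\,\Theta\Phi=\sum_\Lambda\delta_\Lambda(\Phi)\qquad(1\le j\le J).
\end{equation}

All the functions $\phi\in\mathcal S(V)$ to which we apply \eqref{SW} transform by a nontrivial character under rotations of $V_+$. Hence $\omega(g)\phi(0)=0$ for all $g$. If $\Lambda\cap W_i\ne0$, this line splits off from $\Lambda$, and so $\delta_\Lambda(\phi_1\otimes\dots\otimes\phi_j)=0$. We call $\Lambda$ \emph{nondegenerate} if $\Lambda\cap W_i=0$ for all $i$.

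For $j=2$ the nondegenerate Lagrangians are graphs of rational matrices of determinant $-1$. Their $\SL_2(\Z)^2$-orbits are represented by the functionals $\Phi\mapsto\int_V\Phi(qv,v)\,dv$ with integers $q\ge1$. Writing $q(\gamma)$ for the least common denominator of the entries of $\gamma$, we obtain
\begin{equation}\label{two}
\E\big[\Theta\phi\,\overline{\Theta\phi'}\big]=\sum_{\gamma\in\SL_2(\Q)}q(\gamma)^{-(n+2)/2}\langle\omega(\gamma)\phi,\phi'\rangle .
\end{equation}
The matrices with $q(\gamma)=q$ form $q^2\prod_{p\mid q}(1+1/p)\le q^3$ cosets of $\SL_2(\Z)$.

\subsection{The lift}
The vectors $\varphi_\alpha=\psi_{k+|\alpha|}\otimes H_\alpha$ all have weight $\kappa$. Let $u$ be a bounded function on $\HH$ which is either compactly supported, or supported on $\fF$ and rapidly decaying. Define the Schwartz functions
\[
\phi_\alpha[u]=\sqrt k\int_\HH u(\tau)\,\omega(g_\tau)\varphi_\alpha\,d\mu,\qquad
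\Psi_\ell[u]=\sqrt k\int_\HH u(\tau)\,\omega^+(g_\tau)\psi_\ell\,d\mu .
\]
The additive lift of $f$ is $F_f=\Theta\phi_0[f^*1_\fF]$. For the Poincar\'e series $P_m$, unfolding gives
\begin{equation}\label{poin}
F_{P_m}=\sqrt k\,2^{n/4}c_k\frac{\Gamma(k)}{(2\pi)^k}\,\mathcal P_m,\qquad \mathcal P_m(Z)=\sum_{v\in L,\ Q(v)=m}(v,Z)^{-k}.
\end{equation}
Hence every $F_f$ is a holomorphic modular form of weight $k$.

\begin{lem}\label{L2}
{\rm(a)} If $u$ is supported on $\fF$, then $\|\Theta\phi_\alpha[u]\|_2\ll\|u\|_2$.

{\rm(b)} We have $\langle F_f,F_{f'}\rangle=8\pi\langle f',\mathcal Rf\rangle$, where $\mathcal R$ is a linear combination of Hecke operators with $\|\mathcal R-1\|\le1/4$.
\end{lem}

\begin{proof}
By \eqref{two} and \eqref{coef}, $\|\Theta\phi_\alpha[u]\|_2^2$ is bounded by the quadratic form in $|u|$ with symmetric kernel $k\sum_\gamma q(\gamma)^{-6}(\cosh\frac12d(\gamma\tau,\tau'))^{-k-1}$. The integral of this kernel over $\tau\in\fF$ is $\ll\sum_qq^{-3}$. Schur's test gives (a).

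At $\operatorname{diag}(e^{r/2},e^{-r/2})$ the matrix coefficient of $\varphi_0$ equals $(\cosh\frac r2)^{-k-1-n/2}$. Integrate in polar coordinates about $\tau'$. The mean value property of $f$ contributes a further factor $(\cosh\frac r2)^{-\kappa}$, so \eqref{coef} with $a=2k+2$ gives
\[
\int_\HH f^*(\tau)\langle\omega(g_\tau)\varphi_0,\omega(g_{\tau'})\varphi_0\rangle\,d\mu(\tau)=\frac{4\pi}kf^*(\tau').
\]
Unfolding \eqref{two} now gives (b), with $\mathcal Rf=\sum_{\gamma\in\SL_2(\Z)\backslash\SL_2(\Q)}q(\gamma)^{-(n+2)/2}f|_\kappa\gamma$. The terms with $q\ge2$ have total norm at most $\zeta(3)-1<1/4$.
\end{proof}

From now on $f$ is a Hecke eigenform, scaled so that $F=F_f$ has norm one. By Lemma \ref{L2}, $\langle f,f\rangle\asymp1$. We need two known facts. The first follows from \cite{HS}, and the second is \cite[Theorem 1.1]{BKY}:
\begin{equation}\label{facts}
\lim_{Y\to\infty}\limsup_{k\to\infty}\int_{\fF\cap\{y>Y\}}|f^*|^2d\mu=0,\qquad\|f^*\|_{L^4(\fF)}\ll k^{1/12+\eps}.
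\end{equation}

\subsection{Taylor coefficients}
Put $F_\alpha=\Theta\phi_\alpha[f^*1_\fF]$ and
\[
N_k(z,w)=1-\frac{z\cdot\bar w}k+\frac{(z\cdot z)(\overline{w\cdot w})}{4k^2}.
\]

\begin{lem}\label{taylor}
With $b_a^2=(k+a)!/(k!\,k^a)$, we have
\[
\cF_h(z)=\sum_\alpha b_{|\alpha|}F_\alpha(h)\frac{z^\alpha}{\sqrt{\alpha!}},\qquad\E\big[\cF_h(z)\overline{\cF_h(w)}\big]=N_k(z,w)^{-k}.
\]
Moreover $\E[F_\alpha\bar F_\beta]\to1_{\alpha=\beta}$ and $\E[F_\alpha F_\beta]=0$.
\end{lem}

\begin{proof}
The value $F(hZ)$ is obtained by replacing $\varphi_0$ in the definition of $F(h)$ by
\[
2^{n/4}c_k\Big(\frac{2(v,Z')}{(Z,Z')}\Big)^k\exp\Big(\pi(v,v)-4\pi\frac{(v,Z)(v,Z')}{(Z,Z')}\Big)
\]
with $Z'=\bar Z$. Near $(Z_0,\bar Z_0)$ the resulting function is holomorphic in $(Z,Z')\in\mathcal C\times\bar{\mathcal C}$. Its restriction to $Z'=\bar Z$ is holomorphic in $Z$, so it does not depend on $Z'$. For $Z=Z(\zeta)$ and $Z'=\bar Z_0$ the kernel is
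\[
2^{n/4}\psi_k(v_+)\exp\big(-\pi|v_-|^2+4\pi s\,\zeta\cdot v_--2\pi s^2\zeta\cdot\zeta\big).
\]
The expansion follows from \eqref{herm} with $t=2\sqrt\pi s\zeta$.

The group $G$ is transitive on $\{Z\in\mathcal C:(Z,\bar Z)=2\}$, so $\E|F(hZ)|^2=(2/(Z,\bar Z))^k$. This is the covariance formula for $z=w$, and the general case follows by holomorphy. Since $N_k(z,w)^{-k}\to e^{z\cdot\bar w}$, we obtain the limit of $\E[F_\alpha\bar F_\beta]$. Finally, $F_\alpha F_\beta$ transforms by a nontrivial character of $\SO(V_+)$.
\end{proof}

\section{Reduction of the proof to estimates for Lagrangian functionals}\label{s:red}

\subsection{The main estimates}
For $\Phi\in\mathcal S(V_+^t)$ and $(a,b)\in V_+^t\times V_+^t=W^t\otimes V_+$, define the ambiguity function
\[
A_\Phi(a,b)=\int\Phi(x+a/2)\overline{\Phi(x-a/2)}\,e(b\cdot x)\,dx .
\]
For $\Psi\in\mathcal S(V_+)$ put $M(\Psi)=\sup_{\gamma\in\SL_2(\Z)}\|\omega^+(\gamma)\Psi\|_\infty$. The quantities $M(\Psi)$ and $\|A_\Psi\|_4=\|\Psi\|_{U^3}^2$ are unchanged by complex conjugation. Call $\Lambda$ \emph{paired} if it is a direct sum of nondegenerate Lagrangians in $W_a\oplus W_b$, where $\{a,b\}$ runs over a perfect matching of $\{1,\dots,j\}$. The matching is then unique.

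\begin{prop}\label{key}
Let $\Psi_1,\dots,\Psi_j\in\mathcal S(V_+)$ have $L^2$-norm at most $1$, and put $\Phi=\Psi_1\otimes\dots\otimes\Psi_j$.

{\rm(a)} Let $\eta\le1$, and suppose that $M(\Psi_i)\le\eta$ and $\|A_{\Psi_i}\|_4\le\eta$ for all $i$. Then $|\delta_\Lambda^+(\Phi)|\le\eta$ for every Lagrangian $\Lambda$ that is not paired.

{\rm(b)} Let $M\ge1$, and suppose that $M(\Psi_i)\le M$ for all $i$. Then $|\delta_\Lambda^+(\Phi)|\le M^{j-2}$ for every nondegenerate $\Lambda$.
\end{prop}

Let $\Omega=\Omega(Y,B)$ be the hyperbolic disc of radius $B$ about $iY$, where $Y\ge1$. Implied constants may now depend on $B$, but not on $Y$.

\begin{prop}\label{flat}
Let $u$ be supported in $\Omega$, let $\ell=k+O(1)$, and put $\Psi=\Psi_\ell[u]$. Then
\[
\|\Psi\|_2\ll\|u\|_2,\qquad M(\Psi)\ll Y^{1/2}\min\big(\|u\|_2,\ k^{-1/8}\|u\|_4\big),\qquad\|A_\Psi\|_4\le\ell^{-1/8}\|\Psi\|_2^2 .
\]
\end{prop}

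\subsection{Summation over Lagrangians}
Let $u_1,\dots,u_j$ be supported in $\Omega$, with $\|u_i\|_2\ll1$. Let $\phi_i$ be $\phi_{\alpha_i}[u_i]$ or its complex conjugate.

\begin{lem}\label{sum}
Let $\mathcal L$ be a set of Lagrangians. Suppose that $|\delta_\Lambda^+(\otimes_i\Psi_i)|\le\Delta$ for all $\Lambda\in\mathcal L$ whenever $\Psi_i$ is $\Psi_{k+|\alpha_i|}[u_i']$ or its conjugate, with $|u_i'|\le|u_i|$. Then, with $C_0=C_0(n,j)$ and any $0<\eps<1$,
\[
\sum_{\Lambda\in\mathcal L}|\delta_\Lambda(\otimes_i\phi_i)|\ll k^{C_0\eps}\Delta^{1-\eps}\sum_{\Lambda\in\mathcal L}\hgt_Y(\Lambda)^{-n/2-\eps}.
\]
\end{lem}

\begin{proof}
Let $g=(g_{\tau_1},\dots,g_{\tau_j})$ with $\tau_i\in\Omega$, and let $\gamma$ represent $\Lambda$. In the Iwasawa decomposition of $\gamma g$, the $\mathrm{GL}_j$-component has determinant $\asymp\hgt_Y(\Lambda)^{-1}$. The maximal compact subgroup preserves the span of the Hermite functions of a given degree $N$, and unit vectors in that span have sup-norm $(2+N)^{O(1)}$. So for such a unit vector $\Phi$,
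\begin{equation}\label{triv}
|\delta_\Lambda^\pm(\omega^\pm(g)\Phi)|\ll(2+N)^{O(1)}\hgt_Y(\Lambda)^{-\dim V_\pm/2}.
\end{equation}
Integrating against the $u_i'$ gives $|\delta_\Lambda^+(\otimes\Psi_i)|\ll k^{C_0}\hgt_Y(\Lambda)^{-1}$. Combined with the hypothesis, this yields
\begin{equation}\label{plus}
|\delta_\Lambda^+(\otimes\Psi_i)|\ll k^{C_0\eps}\Delta^{1-\eps}\hgt_Y(\Lambda)^{-\eps}.
\end{equation}

For $\tau\in\Omega$, the function $\omega^-(g_{iY}^{-1}g_\tau)H_\alpha$ stays in a bounded subset of $\mathcal S(V_-)$. Its Hermite coefficients $a_\beta(\tau)$ therefore decay faster than any power of $|\beta|$, uniformly in $\tau$. We have
\[
\phi_\alpha[u]=\sum_\beta\Psi_{k+|\alpha|}[a_\beta u]\otimes\omega^-(g_{iY})H_\beta .
\]
Insert this in each factor. Bound $\delta_\Lambda^+$ by \eqref{plus} and $\delta_\Lambda^-$ by \eqref{triv}. The sums over the indices $\beta$ converge, and the lemma follows.
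\end{proof}

\subsection{Wick's formula}
Put $F_\alpha^B=\Theta\phi_\alpha[f^*1_{\fF\cap\Omega(1,B)}]$. By Lemma \ref{L2}(a) and \eqref{facts},
\begin{equation}\label{tail}
\lim_{B\to\infty}\limsup_{k\to\infty}\|F_\alpha-F_\alpha^B\|_2=0 .
\end{equation}

\begin{prop}\label{wick}
Let $1\le j\le J$, and let each $S_i$ be $F^B_{\alpha_i}$ or its conjugate. Then
\[
\E[S_1\cdots S_j]=\sum_{\pi}\prod_{\{a,b\}\in\pi}\E[S_aS_b]+O_B(k^{-1/24+\eps}),
\]
where $\pi$ runs over the perfect matchings of $\{1,\dots,j\}$.
\end{prop}

\begin{proof}
Apply \eqref{SW}. By the case $j=2$ of that formula, the paired Lagrangians contribute exactly the main term. For $|u'|\le|f^*|1_{\fF\cap\Omega(1,B)}$ and $\Psi=\Psi_\ell[u']$, Proposition \ref{flat} and \eqref{facts} give
\[
\|\Psi\|_2\ll1,\qquad M(\Psi)\ll k^{-1/24+\eps},\qquad\|A_\Psi\|_4\ll k^{-1/8}.
\]
By Proposition \ref{key}(a), Lemma \ref{sum} applies to all remaining Lagrangians with $Y=1$ and $\Delta\ll k^{-1/24+\eps}$. The series in that lemma converges because $n/2\ge j+1$.
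\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{taylor}, $\E|\cF_h(z)|^2$ is locally bounded, uniformly in $k$. So the laws of $\cF_h$ are tight, by Montel's theorem. Along a sequence defining a local limit, $(F_\alpha)$ converges in law to $(\xi_\alpha)$. Pass to a subsequence on which the family $(F_\alpha,F_\alpha^B)$, with $B\in\mathbb N$, converges jointly in law to $(\xi_\alpha,\xi_\alpha^B)$.

By Proposition \ref{wick}, each $F_\alpha^B$ is bounded in $L^J$, so moments of order less than $J$ converge. Let $g^B$ be the centred Gaussian family with the same second moments as $\xi^B$. The proposition shows that $\E P(\xi^B,\bar\xi^B)=\E P(g^B,\bar g^B)$ if $\deg P<J$. By Fatou's lemma, the inequality $\le$ holds if $P\ge0$ and $\deg P=J$.

Now let $B\to\infty$. By \eqref{tail} and Lemma \ref{taylor}, $\xi_\alpha^B\to\xi_\alpha$ in $L^2$, and the second moments of $g^B$ tend to those of $g$. Hence $\xi_\alpha^B$ is bounded in $L^J$ uniformly in $B$, and converges in $L^p$ for every $p<J$. This gives the equality in the theorem. A second use of Fatou's lemma gives the inequality.
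\end{proof}

\begin{proof}[Proof of Corollary \ref{berry}]
For any local limit put $S=\sqrt2\operatorname{Re}\xi_0$. Theorem \ref{main} and Taylor's formula give
\[
|\E e^{itS}-e^{-t^2/2}|\le\frac{2|t|^J}{2^{J/2}(J/2)!}\le2(|t|/T)^J,\qquad T=\sqrt{J/e}.
\]
By Esseen's smoothing inequality on $[-T,T]$, the distribution function of $S$ is within $O(1/J+1/T)$ of the Gaussian one, with an absolute constant. This proves (a).

By tightness we can choose $k(n)$ so that, for $k\ge k(n)$, the law of $\cF_h$ on $\{|z|\le n\}$ is within Prokhorov distance $1/n$ of that of some local limit. It then suffices to prove (b) for an arbitrary choice of local limit in each dimension. Their restrictions to $\C^m$ all have covariance $e^{z\cdot\bar w}$, so they are tight. Each moment of their Taylor coefficients is Gaussian once $n$ is large, and the Gaussian law is determined by its moments.
\end{proof}

\section{Proof of Proposition \ref{key}}\label{s:key}

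\subsection{Ambiguity functions}
The function $A_\Phi$ is a matrix coefficient of the Schr\"odinger representation. It is a Schwartz function, it is multiplicative on tensor products, and it satisfies
\begin{equation}\label{cov}
|A_\Phi|\le A_\Phi(0)=\|\Phi\|_2^2,\qquad A_{\omega^+(g)\Phi}(\xi)=A_\Phi(\xi g)\quad(g\in\Sp_{2t}(\R));
\end{equation}
see \cite{Fo}. Write $\Phi=\Phi(x,x')$ with $x\in V_+$. Let $\varrho$ be the positive operator on $L^2(V_+)$ with kernel $\int\Phi(x_1,x')\overline{\Phi(x_2,x')}\,dx'$. Plancherel's theorem gives
\begin{equation}\label{pur}
\int_{W_1\otimes V_+}|A_\Phi|^2=\tr\varrho^2\le(\tr\varrho)^2=\|\Phi\|_2^4 .
\end{equation}
For a lattice $I$ of rank $r$, we define the measure on $I\otimes V_+\cong V_+^r$ by means of a $\Z$-basis.

\begin{lem}\label{amb}
Let $\Phi\in\mathcal S(V_+^t)$ and $\Psi\in\mathcal S(V_+)$.

{\rm(a)} Let $I\subset W^t$ be primitive and isotropic of rank $r$. There are a symplectic identification $I^\perp/I\cong W^{t-r}$ and a function $\Phi_I\in\mathcal S(V_+^{t-r})$ such that
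\[
\int_{I\otimes V_+}A_\Phi(\xi_0+\xi)\,d\xi=A_{\Phi_I}(\bar\xi_0)\qquad(\xi_0\in I^\perp\otimes V_+),
\]
where the bar denotes reduction modulo $I$. If $r=t$, the integral equals $|\delta_I^+(\Phi)|^2$.

{\rm(b)} If $e_1,e_2\in W^t$ and $\langle e_1,e_2\rangle\ne0$, then $\iint|A_\Phi(e_1\otimes v_1+e_2\otimes v_2)|^2dv_1dv_2\le\|\Phi\|_2^4$.

{\rm(c)} If $0\ne w\in W$, then for all $x\in V_+$ and $\xi\in W\otimes V_+$,
\[
0\le\int A_\Psi(w\otimes v)e(v\cdot x)\,dv\le M(\Psi)^2,\qquad\int|A_\Psi(\xi+w\otimes v)|^2dv\le M(\Psi)^2\|\Psi\|_2^2 .
\]
\end{lem}

\begin{proof}
We use \eqref{cov} throughout. For (a), move $I$ by an element $\gamma\in\Sp_{2t}(\Z)$ to the span of the first $r$ of the $b$-coordinates. By Fourier inversion, integration over these sets the first $r$ components of $x$ equal to zero. So we may take $\Phi_I=(\omega^+(\gamma)\Phi)(0,\cdot)$.

For (b), put $m=\langle e_1,e_2\rangle$. A real symplectic map sends $(e_1,e_2/m)$ to the standard basis of $W_1$. By \eqref{pur} the integral is at most $m^{-2}\|\Phi\|_2^4$, and $m$ is a nonzero integer.

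For (c), we may apply an element of $\SL_2(\Z)$ and assume that $w=(0,c)$ with an integer $c\ge1$. The first integral is then $c^{-2}|\Psi(-x/c)|^2$. For $\xi=(a,b)$, the second is $c^{-2}\int|\Psi(x+a)\Psi(x)|^2dx$.
\end{proof}

\subsection{Filtration of a Lagrangian}
Put $I_t=\Lambda\cap(W_1\oplus\dots\oplus W_t)$ and $\Phi_t=\Psi_1\otimes\dots\otimes\Psi_t$, and define
\[
E_t=\int_{I_t\otimes V_+}A_{\Phi_t}=\|(\Phi_t)_{I_t}\|_2^2 .
\]
Then $E_0=1$ and $E_j=|\delta_\Lambda^+(\Phi)|^2$. The quotient $I_t/I_{t-1}$ embeds in $W_t$. Let $r_t\in\{0,1,2\}$ be its rank.

\begin{lem}\label{step}
If $r_t=1$, then $E_t\le M(\Psi_t)^2E_{t-1}$. Otherwise $E_t\le E_{t-1}$.
\end{lem}

\begin{proof}
If $r_t=0$, then $E_t=\|\Psi_t\|_2^2E_{t-1}$. For the other cases let $\Phi'=(\Phi_{t-1})_{I_{t-1}}$.

If $r_t=1$, write $I_t=I_{t-1}\oplus\Z(e_1,w)$ with $e_1\in I_{t-1}^\perp\subset W^{t-1}$ and $0\ne w\in W_t$. By Lemma \ref{amb}(a),
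\[
E_t=\int A_{\Phi'}(\bar e_1\otimes v)A_{\Psi_t}(w\otimes v)\,dv .
\]
The subspace $\bar e_1\otimes V_+$ is isotropic, so the first factor is a positive definite function of $v$. By Bochner's theorem it is the Fourier transform of a positive measure of mass $E_{t-1}$. Now apply Lemma \ref{amb}(c).

If $r_t=2$, write $I_t=I_{t-1}\oplus\Z(e_1,w_1)\oplus\Z(e_2,w_2)$. By isotropy, $\langle e_1,e_2\rangle=-\langle w_1,w_2\rangle\ne0$. We have
\begin{equation}\label{rank2}
E_t=\iint A_{\Phi'}(\bar e_1\otimes v_1+\bar e_2\otimes v_2)\,A_{\Psi_t}(w_1\otimes v_1+w_2\otimes v_2)\,dv_1dv_2 .
\end{equation}
Apply the Cauchy--Schwarz inequality, and then Lemma \ref{amb}(b) to each factor.
\end{proof}

If $\Lambda$ is nondegenerate, then $r_1=0$. Also $r_j=2$, since the projection of $\Lambda$ to $W_j$ has orthogonal complement $\Lambda\cap W_j=0$. So Lemma \ref{step} proves Proposition \ref{key}(b).

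\subsection{The first nontrivial step}
We prove part (a) by induction on $j$. Under its hypotheses $E_t$ is nonincreasing, whatever the Lagrangian. Let $t$ be the least index with $I_t\ne0$. It suffices to show that $E_t\le\eta^2$, or else to reduce to a smaller $j$. If $r_t=1$, this is Lemma \ref{step}.

Suppose that $r_t=2$, and keep the notation of \eqref{rank2}. Now $\Phi'=\Phi_{t-1}$. For $a<t$, let $p_a\colon\Z^2\to W_a$ send the standard basis to the $W_a$-components of $e_1$ and $e_2$. Since $\sum_{a<t}\det p_a=\langle e_1,e_2\rangle\ne0$, some $p_a$ has rank two.

Assume first that $p_b=0$ for all $b\ne a$. Then $I_t$ is a nondegenerate Lagrangian in $W_a\oplus W_t$. Since $\Lambda\subset I_t^\perp$, we have $\Lambda=I_t\oplus\Lambda'$, where $\Lambda'$ is a Lagrangian in the other $j-2$ summands and is not paired. The quantity $|\delta_\Lambda^+(\Phi)|$ factors accordingly. The factor from $I_t$ is at most $1$ by Lemma \ref{step}, and the other is at most $\eta$ by induction.

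Otherwise $p_b\ne0$ for some $b\ne a$. Apply Cauchy--Schwarz to \eqref{rank2}, and bound all but two factors of $A_{\Phi'}$ by $1$. This gives
\[
E_t^2\le\int_{\Z^2\otimes V_+}|A_{\Psi_a}(p_av)|^2\,|A_{\Psi_b}(p_bv)|^2\,dv .
\]
If $p_b$ has rank two, both maps have Jacobian at least $1$. The integral is then at most $\|A_{\Psi_a}\|_4^2\|A_{\Psi_b}\|_4^2\le\eta^4$. If $p_b$ has rank one, change the basis of $\Z^2$ so that
\[
p_bv=w\otimes v_1,\qquad p_av=w'\otimes v_1+w''\otimes v_2,\qquad w,w''\ne0 .
\]
Integrate over $v_2$ and then over $v_1$, using Lemma \ref{amb}(c) each time. The result is again at most $\eta^4$. So $E_t\le\eta^2$ in both cases. \qed

\section{Proof of Proposition \ref{flat}}\label{s:flat}

The bound for $\|\Psi\|_2$ follows from \eqref{coef} and Schur's test.

\subsection{The sup-norm}
Let $\gamma\in\SL_2(\Z)$. Since $\psi_\ell$ is a weight vector,
\[
|\omega^+(\gamma)\Psi(v)|\le\sqrt k\int_{\gamma\Omega}|u(\gamma^{-1}\tau)|\,y^{1/2}|\psi_\ell(\sqrt y\,v)|\,d\mu .
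\]
On the disc $\gamma\Omega$ we have $y\ll Y$, and the slice at height $y$ has Euclidean length $O(y)$. Also $|\psi_\ell(\sqrt y\,v)|^2=2t^\ell e^{-t}/\ell!$ with $t=2\pi y|v|^2$. For fixed $r\ge1$, Stirling's formula therefore gives
\[
\int_{\gamma\Omega}y^{r/2}|\psi_\ell(\sqrt y\,v)|^r\,d\mu\ll Y^{r/2}\int_0^\infty\Big(\frac{t^\ell e^{-t}}{\ell!}\Big)^{r/2}\frac{dt}t\ll Y^{r/2}k^{-r/4-1/2}.
\]
H\"older's inequality with $r=2$ and with $r=4/3$ gives the two bounds for $M(\Psi)$.

\subsection{The Gowers norm}
Here we use only that $\Psi(e^{i\theta}s)=e^{i\ell\theta}\Psi(s)$. Normalize $\|\Psi\|_2=1$, and put
\[
\Phi(x,x')=\Psi(s_1)\Psi(s_2),\qquad s_1=\frac{x+x'}{\sqrt2},\quad s_2=\frac{x-x'}{\sqrt2}.
\]
Then $A_\Phi(\xi,0)=A_\Psi(\xi/\sqrt2)^2$ for $\xi\in W_1\otimes V_+$. So \eqref{pur} gives $4\|A_\Psi\|_4^4=\tr\varrho^2\le\|\varrho\|$. The operator $\varrho$ commutes with the rotations $R_\theta$ of $V_+$. Its norm is thus at most its trace on a single isotypic subspace, and so
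\[
4\|A_\Psi\|_4^4\le\frac1{2\pi}\int_0^{2\pi}|\tr(\varrho R_\theta)|\,d\theta,\qquad\tr(\varrho R_\theta)=\iint\Phi(e^{i\theta}x,x')\overline{\Phi(x,x')}\,dx\,dx'.
\]
In the coordinates $(s_1,s_2)\in\C^2$, rotation of $x$ alone is the matrix
\[
e^{i\theta/2}\begin{pmatrix}\cos\frac\theta2&i\sin\frac\theta2\\ i\sin\frac\theta2&\cos\frac\theta2\end{pmatrix}.
\]
Decompose $\Psi\otimes\Psi$ under $\mathrm{SU}(2)$. It has weight $2\ell$ for the scalar matrices. By the Peter--Weyl theorem on each sphere, only spins $m\ge\ell$ occur. It is also fixed by the diagonal torus of $\mathrm{SU}(2)$. A unit vector of weight zero and spin $m$ has matrix coefficient equal to the Legendre polynomial of degree $m$ at $\cos\theta$, which is at most $(2/(\pi m|\sin\theta|))^{1/2}$ in absolute value by Bernstein's inequality. Hence $|\tr(\varrho R_\theta)|\le(\ell|\sin\theta|)^{-1/2}$, and $4\|A_\Psi\|_4^4\le2\ell^{-1/2}$. \qed

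\section{Growth of $L^p$-norms}\label{s:Lp}

In this section we prove Theorem \ref{Lp}. Write $f=a\sum_m\lambda(m)m^{(\kappa-1)/2}e(m\tau)$. We use Deligne's bound $\lambda(m)\ll m^\eps$. The Rankin--Selberg formula and the estimate $L(1,\operatorname{sym}^2f)=k^{o(1)}$ (see \cite{HL}) give
\begin{equation}\label{a1}
|a|^2\,\Gamma(\kappa-1)(4\pi)^{1-\kappa}=k^{-1+o(1)}.
\end{equation}

\subsection{The upper bound}
\begin{lem}\label{eis}
For $\sigma>j+1$ and $Y\ge1$, the sum of $\hgt_Y(\Lambda)^{-\sigma}$ over nondegenerate $\Lambda$ is $O_\sigma(Y^{j\sigma/2+1-\sigma})$.
\end{lem}

\begin{proof}
These Lagrangians have $C\ne0$. By Siegel's parametrization \cite[\S11]{Ma}, the Lagrangians with $\operatorname{rank}C=r$ correspond to pairs $(R,S)$. Here $R$ is a primitive $j\times r$ matrix modulo $\mathrm{GL}_r(\Z)$, and $S$ is a rational symmetric $r\times r$ matrix. One has
\[
|\det(CZ+D)|=\nu(S)\,|\det({}^tRZR+S)|,
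\]
where $\nu(S)$ depends only on $S$ modulo $1$. Replacing $Z=iY$ by $Z=T+iY$, with $T$ real symmetric and bounded, changes each term by a bounded factor. So we may average over $T$ modulo $1$. The rank $r$ part of $\sum|\det(CZ+D)|^{-\sigma}$ then becomes
\[
\sum_R\sum_{S\bmod1}\nu(S)^{-\sigma}\int|\det(iY\,{}^tRR+S')|^{-\sigma}dS'=C_r\,Y^{r(r+1)/2-r\sigma},
\]
where $S'$ runs over real symmetric matrices. The constant $C_r$ is finite, by convergence at $Y=1$. The exponent is largest for $r=1$.
\end{proof}

Cut $\fF$ into $\fF_1=\fF\cap\{y<2\}$ and $\fF_Y=\fF\cap\{Y\le y<2Y\}$ for $Y=2,4,8,\dots$. Put $F^{(Y)}=\Theta\phi_0[f^*1_{\fF_Y}]$ and $m_Y=\|f^*1_{\fF_Y}\|_2$. For $Y\ge2$, Parseval's identity and \eqref{a1} give
\[
m_Y^2\ll k^{-1+\eps}\sum_m\lambda(m)^2\frac{\Gamma(\kappa-1,4\pi mY)}{\Gamma(\kappa-1)} .
\]
The quotient is at most $\min(1,2^ke^{-2\pi mY})$. Hence $m_Y^2\ll k^\eps/Y$ for all $Y$, and $m_Y^2\ll e^{-Y}$ for $Y\ge k$.

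By periodicity $F^{(Y)}=\Theta\phi_0[u]$, where $u=Y^{-1}f^*\sum_{0\le b<Y}1_{\fF_Y+b}$. This function is supported in $\Omega(Y,B)$ with $B$ absolute, and $\|u\|_2=Y^{-1/2}m_Y$. Apply \eqref{SW} and Lemma \ref{sum} with $j=J$ and $u_i=u/\|u\|_2$, conjugating half of the factors. Only nondegenerate Lagrangians contribute. For these, Propositions \ref{key}(b) and \ref{flat} allow $\Delta\ll Y^{J/2-1}$. By Lemma \ref{eis},
\[
\|F^{(Y)}\|_J^J\ll(kY)^\eps\,Y^{-J/2}m_Y^J\cdot Y^{J/2-1}\cdot Y^{Jn/4+1-n/2}=(kY)^\eps\,Y^{(J-2)n/4}m_Y^J .
\]
Interpolating with Lemma \ref{L2}(a) gives $\|F^{(Y)}\|_p\ll(kY)^\eps Y^{n/4-n/(2p)}m_Y$ for $2\le p\le J$. Summing over $Y$, we obtain $\|F\|_p\ll k^{\delta(p)+\eps}$.

\subsection{The lower bound}
We test $F$ against the form $\mathcal P_1$ of \eqref{poin}. Petersson's formula gives $\langle P_1,P_1\rangle\sim\Gamma(\kappa-1)(4\pi)^{1-\kappa}$, and $\langle f,P_1\rangle=a\,\Gamma(\kappa-1)(4\pi)^{1-\kappa}$. By Lemma \ref{L2}(b), \eqref{poin} and \eqref{a1},
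\[
\|\mathcal P_1\|_2\asymp2^{-k/2}k^{-n/4},\qquad|\langle F,\mathcal P_1\rangle|\gg k^{-1/2-\eps}\|\mathcal P_1\|_2 .
\]
The vectors of $L$ with $Q(v)=1$ form finitely many $\Gamma$-orbits, and their stabilizers have finite covolume. So unfolding gives
\[
\|\mathcal P_1\|_1\ll\int_{Q(v)=1}|v_+|^{-k}\,dv\ll\int_{\R^n}(2+|x|^2)^{-k/2}dx\ll k^{-n/4}\|\mathcal P_1\|_2 .
\]
By interpolation, $\|\mathcal P_1\|_{p'}\ll k^{-n/4+n/(2p)}\|\mathcal P_1\|_2$, where $1/p+1/p'=1$. H\"older's inequality now gives $\|F\|_p\gg k^{(n-2)/4-n/(2p)-\eps}$. Since also $\|F\|_p\ge1$, Theorem \ref{Lp} follows. \qed

\section{Equidistribution of mass and of zero divisors}\label{s:zeros}

Normalize the invariant metric on $\mathcal D$ to be $2|d\zeta|^2$ at $\zeta=0$. In the coordinate $z=\sqrt{2k}\,\zeta$ it is then $(1+o(1))|dz|^2/k$ for $|z|=o(\sqrt k)$. In the chart centred at $hZ_0$, the mass density $|F|^2$ equals $|\cF_h(z)|^2N_k(z,z)^k$.

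\begin{lem}\label{var}
Suppose that $r_k\sqrt k\to T<\infty$. Along a sequence defining a local limit, $\mathcal M(h,r_k)$ converges in law to a variable $\mathcal M_T$ of mean $1$. If $T>0$, its variance is at most $n!\,T^{-2n}$. If $n\ge18$, its variance is positive.
\end{lem}

\begin{proof}
Let $w_\alpha$ be the mean of $|z^\alpha|^2e^{-|z|^2}/\alpha!$ over the ball $|z|\le T$, or its value at $0$ if $T=0$. Then $\sum w_\alpha=1$ and $w_\alpha\le n!\,T^{-2n}$. Up to an error tending to zero in $L^1(X)$, $\mathcal M(h,r_k)$ is the mean of $|\cF_h(z)|^2e^{-|z|^2}$ over this ball. That mean equals $\sum_\alpha w_\alpha b_{|\alpha|}^2|F_\alpha|^2$. By Lemma \ref{taylor}, the terms with $|\alpha|>A$ have expectation tending to $\sum_{|\alpha|>A}w_\alpha$. Hence the limit is $\mathcal M_T=\sum w_\alpha|\xi_\alpha|^2$. By Theorem \ref{main} its variance is at most $\sum w_\alpha^2$, with equality if $J>4$.
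\end{proof}

\begin{prop}\label{sets}
Let $\mathcal E_k\subset\mathcal D$ have finite positive volume. Suppose that, for every fixed $T$, the $T/\sqrt k$-neighbourhood of $\partial\mathcal E_k$ has volume $o(\operatorname{vol}\mathcal E_k)$. Then the mean of $|F|^2$ over $h\mathcal E_k$ tends to $1$ in $L^1(X)$.
\end{prop}

\begin{proof}
The variables in Lemma \ref{var} are nonnegative and have the same mean as their limit, so they are uniformly integrable. Therefore
\[
\limsup_{k\to\infty}\|\mathcal M(\cdot,T/\sqrt k)-1\|_1\le\sqrt{n!}\,T^{-n}.
\]
The same bound holds after averaging $\mathcal M(\cdot,T/\sqrt k)$ over $h\mathcal E_k$. This average is the integral of $|F|^2$ against the normalized indicator function of $h\mathcal E_k$, smoothed at scale $T/\sqrt k$. The smoothing changes the indicator only near the boundary, so it changes the integral by $o(1)$ in $L^1(X)$. Now let $T\to\infty$.
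\end{proof}

\begin{proof}[Proof of Theorem \ref{mass}]
The first assertion is Proposition \ref{sets} for balls, and the last follows from Lemma \ref{var}. Let $\phi$ be continuous and compactly supported. Averaging over balls is self-adjoint, so $\int\phi|F|^2=\int\phi\,\mathcal M(\cdot,k^{-1/4})+o(1)\to\int\phi$. The limit is a probability measure, so the convergence extends to bounded continuous $\phi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{zeros}]
Put $U_k(z)=R_k^{-2}\log|\cF_h(R_kz)|^2$. By the Poincar\'e--Lelong formula, it suffices to show that every subsequence has a further subsequence along which $U_k\to|z|^2$ in $L^1_{\rm loc}$ for almost every $h$.

The functions $\rho_k(z)=-kR_k^{-2}\log N_k(R_kz,R_kz)$ tend to $|z|^2$ locally uniformly. By Proposition \ref{sets} we may pass to a subsequence along which, for almost every $h$,
\begin{equation}\label{ball}
\frac1{\operatorname{vol}\mathcal B}\int_{\mathcal B}\exp\big(R_k^2(U_k-\rho_k)\big)\longrightarrow1
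\end{equation}
for all closed balls $\mathcal B\subset\C^n$ with rational centre and radius. Fix such an $h$.

The function $\exp(R_k^2U_k)$ is subharmonic. So \eqref{ball} gives $U_k\le\sup_{\mathcal B}\rho_k+o(1)$ on the concentric ball of half the radius. Hence $\limsup U_k\le|z|^2$ locally uniformly. In the other direction, \eqref{ball} gives $\liminf\sup_{\mathcal B}(U_k-|z|^2)\ge0$.

By the compactness theorem and Hartogs' lemma for subharmonic functions \cite[Theorem 4.1.9]{Ho}, the sequence $(U_k)$ is relatively compact in $L^1_{\rm loc}$. Each subharmonic limit $U$ satisfies $U\le|z|^2$, and $\sup_{\mathcal B}(U-|z|^2)\ge0$ for every $\mathcal B$. Since $U$ is upper semicontinuous, $U=|z|^2$.
\end{proof}

\end{document}
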